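# Smooth local isometric embedding of surfaces whose curvature vanishes to finite order and changes sign along finitely many arcs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the Gauss curvature $K$ of a smooth surface vanish to finite order at $p$. Suppose that $K$ changes sign only along finitely many Lipschitz arcs issuing from $p$, and that no negatively curved cusp between two arcs is infinitely thin. We prove that a neighbourhood of $p$ has a $C^\infty$ isometric embedding in $\mathbb R^3$. This extends theorems of Han–Khuri and T.-Y. Lin. It covers every nonpositive curvature of finite order and every curvature of finite Milnor number.

## 1. Introduction

A smooth surface embeds isometrically in $\mathbb R^3$ near $p$ if $K(p)\neq0$, or if the metric is analytic. Some hypothesis is needed: the recent preprint [12] constructs a smooth metric, with $K$ vanishing to infinite order at $p$, that has no smooth local isometric immersion. When $K(p)=0$, the main positive results known to me are the following.

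* $K\ge0$: C.-S. Lin [1], with a $C^\infty$ embedding by Hong–Zuily [3] when $K$ has finite order.
* $dK(p)\ne0$: C.-S. Lin [2] and Nakamura–Maeda [4].
* $K\le 0$, under an additional nondegeneracy condition on $\nabla K$: Han–Hong–Lin [5].
* $K$ vanishes to finite order along one smooth curve, or has a nondegenerate critical point: Han [6] and Khuri [7, 8].
* $K$ has finite order and its zero set is two transversal curves: Han–Khuri [9]. They remark that more transversal curves are allowed if at most two sectors are positive. See [10] for $C^\infty$ solutions of related Monge–Ampère equations.
* $K$ has finite order and its zero set is two tangent curves $y=h_i(x)$, subject to monotonicity and derivative conditions: T.-Y. Lin [11]. If $K<0$ in the cusps, he also needs $|h_i|\ge C|x|^{1+\bar\alpha}$ with $\bar\alpha<1$.

The embeddings in [9] and [11] are only finitely differentiable.

Write $\rho=(x^2+y^2)^{1/2}$ and $Q_r=(-r,r)^2$. An *arc* is the graph of a Lipschitz function $h$ on $[0,r)$ or on $(-r,0]$ with $h(0)=0$.

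**Theorem 1.** *Let $g$ be a $C^\infty$ metric on $Q_r$. Suppose that, for some integers $N,M\geq 1$:*

* **(H1)** *$K=O(\rho^N)$ and $\partial_y^NK(0)\ne0$.*
* **(H2)** *There are finitely many arcs (possibly none), disjoint except at $0$, such that on each component of their complement either $K\ge0$ or $K\le0$.*
* **(H3)** *If $h_i<h_j$ are consecutive arcs on the same side of the $y$-axis and $K\le0$ between them, then $h_j-h_i\ge c|x|^M$ for some $c>0$.*

*Then a neighbourhood of $0$ has a $C^\infty$ isometric embedding in $\mathbb R^3$. Moreover, for each $l$ there is $l_0=l_0(l,N,M)$ such that a $C^{l_0}$ metric satisfying (H1)–(H3) has a $C^l$ local isometric embedding.*

No condition is placed on the zeros of $K$ off the arcs.

**Corollary 2.** *Let $g$ be smooth and let $K$ vanish to finite order at $p$. A $C^\infty$ isometric embedding near $p$ exists in each of the following cases.*

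1. *The zero set of $K$ lies in finitely many regular $C^1$ curves issuing from $p$ and otherwise disjoint, and any two of them bounding a negatively curved cusp have finite order of contact.*
2. *$K\le0$ near $p$.*
3. *In some smooth chart, $K$ is a nonvanishing smooth function times a real analytic function. This holds in particular if $K$ has finite Milnor number at $p$.*

*Proof.* A generic choice of the $y$-axis gives (H1), and in case 1 it makes the curves arcs. Finite order of contact means precisely the bound in (H3). Case 2 needs no arcs. In case 3 the arcs are the real Puiseux branches, whose differences are comparable to powers of $|x|$. A germ of finite Milnor number is a polynomial in a suitable smooth chart, by Tougeron's theorem [13]. ∎

**What is new.** Case 1 includes the curvature hypotheses of [9] and [11]. It removes the restriction $\bar\alpha<1$, the side conditions on the curves, and the limits on their number and on the sign pattern. It also gives a $C^\infty$ embedding. Case 2 removes the additional condition in [5]. By case 3, the curvature of a counterexample must have infinite Milnor number, which is a condition of infinite codimension [13]. Examples covered include
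$$y^2-x^{6},\qquad \operatorname{Re}(x+iy)^3,\qquad y(y^2-x^4),\qquad -\bigl(y^2-e^{-1/x^2}\sin(1/x)\bigr)^2 .$$
I do not know whether (H3) can be dropped. I have not tried to match the explicit derivative counts of [9, 11] for metrics of finite regularity.

**Method.** We prove one a priori estimate for the adjoint of the linearised equation on a full neighbourhood, instead of solving sector by sector. Its multiplier is an expanding Lipschitz vector field built from the Puiseux roots of a Taylor polynomial of $K$. The Taylor remainder is controlled by an energy estimate without loss of derivatives across clusters of roots.

The normal form of the linearisation is due to Han and Han–Khuri [9]. The scale $m$ in §4 is of Fefferman–Phong type [14], and the corrected energy in Lemma 9 is modelled on the classical WKB invariant. The vector field is in the spirit of Mostowski [15], and §6 resembles Melrose's radial point estimates. All the estimates we need are proved below.

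## 2. Reduction to a linear estimate

Put $n_0=N+100$ and fix a sequence $(A_j)$. For $\theta\ge1$, call $f$ *$\theta$-bounded* if $\|f\|_{C^j}\le A_j\theta^{(j-n_0)_+}$ for all $j$. Consider operators
$$L=P+bk\,\partial_x+c,\qquad P=\partial_y^2+\partial_x k\,\partial_x. \tag{2.1}$$
Call $L$ *$(\theta,\varepsilon_0)$-admissible* if:

* $k,b,c$ are real, $\theta$-bounded, and supported in a fixed compact set;
* on a fixed neighbourhood of $0$ we have $k(t(x,y),y)=e_0(x,y)K(x,y)$, where $t$ and $\log e_0$ are $\theta$-bounded, $t(0)=0$, and $|\nabla(t-x)(0)|\le\varepsilon_0$.

Let $D=-i\partial_x$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$. For an integer $n\ge0$ set
$$\|v\|_s=\|\langle D\rangle^s\langle D/\theta\rangle^{-n}v\|_{L^2(\mathbb R^2)}.$$

**Proposition 3.** *There are $\varepsilon_0,r_0>0$ with the following property. For every $n$ there is $C_n$ such that, for all $\theta$ large in terms of $n$ and all $(\theta,\varepsilon_0)$-admissible $L$,*
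$$\|v\|_{-3}\le C_n\|Lv\|_0,\qquad v\in C_c^\infty(Q_{r_0}).$$

The independence of $r_0$ from $n$ is what gives a $C^\infty$ embedding.

### Proof of Theorem 1, given Proposition 3

It suffices to solve the Darboux equation
$$\Phi(z):=\frac{\det\nabla^2z}{\det g}-K(1-|\nabla z|^2)=0,\qquad |\nabla z|<1.$$
Indeed, $g-dz^2$ is then flat, and $z$ together with Euclidean coordinates for $g-dz^2$ gives the embedding. Solve formally with $z(x,0)=x^2/2$ and $z_y(x,0)=0$, and apply Borel's lemma. This gives $z_0=x^2/2+O(\rho^3)$ such that $\Phi(z_0)$ vanishes to infinite order at $0$.

Call $z$ *$\theta$-good* if $z-z_0$ has Fourier support in the ball of radius $\theta$ and $\|z-z_0\|_{C^{n_0+10}}\le\varepsilon_1$.

*Normal form.* The tensor $C^{ij}=(\Delta z)g^{ij}-\nabla^i\nabla^jz$ has divergence $-K\nabla z$. Hence
$$\Phi'(z)u=\operatorname{div}(C\,du)+3K\,g(\nabla z,\nabla u).$$
Near $0$ we have $C^{22}>0$ and, with $Y=\partial_y+(C^{12}/C^{22})\partial_x$,
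$$C=C^{22}\,Y\otimes Y+\frac{K(1-|\nabla z|^2)+\Phi(z)}{C^{22}\det g}\,\partial_x\otimes\partial_x .$$
Let $\mathcal L_z$ be obtained from $\Phi'(z)$ by deleting $\Phi(z)$ in this formula. Then
$$|(\Phi'(z)-\mathcal L_z)u|\le C\|\Phi(z)\|_{C^1}\|u\|_{C^2}. \tag{2.2}$$

Solve $Yt=0$ with $t(x,0)=x$. In the coordinates $(t,y)$,
$$(C^{22})^{-1}\mathcal L_z=\partial_y^2+\partial_tk\,\partial_t+b_1k\,\partial_t+b_2\partial_y,$$
where $k$ is a positive multiple of $K$. Conjugation by $\exp(-\frac12\int_0^yb_2)$ gives an operator $L$ of the form (2.1). Its adjoint $L^*$ has the same form.

Suppose $z$ is $\theta$-good. By Bernstein's inequality and the chain rule, all these functions and the inverse coordinate map are $\theta$-bounded, with $A_j$ independent of $\theta$ and of small $\varepsilon_1$. Also $|\nabla(t-x)(0)|\le C\varepsilon_1$. After cutting off the coefficients and fixing $\varepsilon_1$ small, $L^*$ is therefore $(\theta,\varepsilon_0)$-admissible.

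*Linear solvability.* Let $S$ be the closure of $Q_{1/\theta_0}$, with $\theta_0$ large, and put $|f|_{n,\theta}=\max_{i\le n}\theta^{-i}\sup|\nabla^if|$. Let $\theta\ge\theta_0$ be large in terms of $n$, and let $z$ be $\theta$-good. We claim that for each smooth $f$ on $S$ there is $u\in C^n_c(\mathbb R^2)$ with
$$\mathcal L_zu=f\ \text{ on }S,\qquad |u|_{n,\theta}\le C_n\theta^5|f|_{n+6,\theta}. \tag{2.3}$$

The transformations above, and extension from $S$ to functions supported in $2S$, are uniformly bounded in these norms. So we may consider $Lu=f$ with $f$ compactly supported and $|f|_{n+6,\theta}\le1$. Proposition 3 for $L^*$, with $n+3$ in place of $n$, gives $|(f,v)|\le C_n\theta^3\|L^*v\|_0$. By the Hahn–Banach theorem there is a solution on $Q_{r_0}$ with $\|\partial_x^ju\|_{L^2}\le C_n\theta^{j+3}$ for $j\le n+3$. The equation expresses $u_{yy}$ through $x$-derivatives, so $\|u\|_{H^j(Q_{r_0})}\le C_n\theta^{j+3}$ for $j\le n+2$. Take the real part, cut off, and apply Sobolev's inequality. This proves (2.3).

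*Nash–Moser iteration.* Let $S_\theta$ be a smooth real Fourier cutoff to the ball of radius $\theta$, whose symbol is $1$ on the ball of radius $\theta/2$. Fix an integer $a\ge a_0:=n_0+20$ and put $n=2a$. Suppose that $z$ is $\theta$-good and $\sup_S|\Phi(z)|\le\theta^{-a}$.

Since $|\Phi(z)|_{j,\theta}\le C_j$ for every $j$, interpolation gives $|\Phi(z)|_{n+6,\theta}\le C_a\theta^{1-a}$ on $S$. Solve (2.3) with $f=-\Phi(z)$, so that $|u|_{n,\theta}\le C_a\theta^{6-a}$. Put $\theta'=\theta^{3/2}$ and $z'=z+S_{\theta'}u$. On $S$,
$$\Phi(z')=(\Phi'(z)-\mathcal L_z)u+\Phi'(z)(S_{\theta'}u-u)+O(\|u\|_{C^2}^2).$$
Here $\|S_{\theta'}u-u\|_{C^2}\le C_a\theta'^{\,2-n}\theta^{n+6-a}=C_a\theta^{9-2a}$. With (2.2) we get $\sup_S|\Phi(z')|\le C_a\theta^{16-2a}$. So there is a threshold $\vartheta(a)$, independent of $\theta_0$, such that for $\theta\ge\vartheta(a)$,
$$\sup_S|\Phi(z')|\le\theta'^{\,-a-1},\qquad \|z'-z\|_{C^i}\le\theta^{i+7-a}\quad(i\le2a). \tag{2.4}$$

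Let $\theta_{j+1}=\theta_j^{3/2}$. Choose $\theta_0\ge\vartheta(a_0)$ so large that $\sup_S|\Phi(z_0)|\le\theta_0^{-a_0}$ and $\sum_j\theta_j^{-1}\le\varepsilon_1$. Iterate from $z_0$, taking $a_{j+1}=a_j+1$ if $\theta_{j+1}\ge\vartheta(a_j+1)$, and $a_{j+1}=a_j$ otherwise. By (2.4), each $z_j$ is $\theta_j$-good. Since $a_j\to\infty$, the $z_j$ converge in every $C^i$ to a solution on $S$.

For a $C^{l_0}$ metric, keep $a=\max(a_0,l+10)$ fixed, and let $z_0$ be a polynomial with $\Phi(z_0)=O(\rho^{a+1})$. Proposition 3 is then needed for a single $n$. Its proof uses $n_0+2n$ derivatives of the coefficients, and a number of derivatives of $K$ depending only on $N$ and $M$. The whole argument thus uses a number of derivatives of $g$ bounded in terms of $l,N,M$, and gives $z\in C^{l+2}$. ∎

The rest of the paper proves Proposition 3. Constants in $C$, $\lesssim$ and $\sim$ are uniform over admissible operators and independent of $n$ and $\theta$. Constants $C_n$ may also depend on $n$.

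## 3. The geometry of $k$

Put $M_1=N(M+1)$, $B=3M_1+50$ and $M_2=(2N+1)(B+1)$.

**Lemma 4.** *If $\varepsilon_0$ is small, the following hold on a fixed square about $0$.*

**(a)** *We have $|\partial_y^Nk|\sim1$ and $k=O(\rho^N)$. There is $C_0$ such that $|k|\sim\rho^N$ for $|y|\ge C_0|x|$. Moreover,*
$$|k_x|\lesssim|k_y|+|k|^{1/2}. \tag{3.1}$$

**(b)** *We have $|k|\ge c_0\rho^{M_1}$, with $c_0>0$, outside finitely many disjoint "tubes" $\{g_-(x)<y<g_+(x)\}$, each lying over $x>0$ or over $x<0$. For each tube there are arcs $g_-\le h_-\le h_+\le g_+$ such that $k\ge0$ for $h_-<y<h_+$, and $k\le0$ for $g_-<y<h_-$ and for $h_+<y<g_+$.*

**(c)** *There is a Lipschitz function $\beta$, with $\beta(0)=0$ and $\beta_y\ge\frac12$, such that*
$$xk_x+(\beta k)_y=qk+\gamma,\qquad |\gamma|\lesssim|x|^{M_2},\qquad q=\sum_{\mathsf d\in\mathcal D}\frac{\log \mathsf d}{\log\rho}+O\Bigl(\varepsilon_0+\frac1{|\log\rho|}\Bigr).$$
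*Here $\mathcal D$ is a list of $N+1$ Lipschitz functions satisfying $\rho^C\lesssim \mathsf d\lesssim\rho$ and $|\{y:\mathsf d(x,y)<\delta\}|\lesssim\delta$ for all $x$ and $\delta$.*

*Proof.* The map $(x,y)\mapsto(t,y)$ is $C^1$-close to the identity near $0$. It preserves (H1)–(H3) and the assertion (b), with uniform constants. Discard the arcs across which $K$ does not change sign. This preserves (H3), and $K=0$ on the remaining arcs.

**(a)** Only (3.1) needs proof, and we may assume $N\ge2$. Take a point where $k\neq0$, at distance $\Delta$ from the union of the arcs and the origin. Since $k$ has one sign on the disc of radius $\Delta$, Taylor's formula gives
$$|\nabla k|\lesssim|k|^{1/2}+|k|/\Delta.$$
So we may assume $\Delta\le|k|^{1/2}$.

If the nearest point lies on an arc on the same side of the $y$-axis, then $k$ has a zero at vertical distance $O(\Delta)$. Thus $|k|\lesssim|k_y|\Delta+\Delta^2$. Otherwise $\Delta\gtrsim\rho$, and $|k|\lesssim\Delta^2$. In both cases (3.1) follows.

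**(b)** We work with $K$ on $x>0$; the other side is symmetric. Let $K_0$ be the Taylor polynomial of $K$ of degree $M_2$. By the Weierstrass and Puiseux theorems,
$$K_0=(\text{unit})\cdot\prod_j(y-r_j(x))^{n_j},\qquad\sum n_j=N.$$
The $r_j=O(x)$ are distinct convergent Puiseux series, and the list is invariant under complex conjugation.

Fix an irrational $M'\in(M,M+1)$. Each of $|r_i-r_j|$ and $|\operatorname{Im}r_j|$, divided by $x^{M'}$, tends to $0$ or to $\infty$. Group together roots that differ by $o(x^{M'})$. For each group with imaginary parts $o(x^{M'})$, choose a representative $r_j$ and take the tube $|y-\operatorname{Re}r_j|<x^{M'}$.

These tubes are disjoint for small $x$. Outside them $|y-r_j|\gtrsim\rho^{M'}$ for all $j$, so $|K|\gtrsim\rho^{M_1}$. Every arc therefore lies in one tube. By (H3), no tube contains two arcs bounding a negative sector. Hence the sequence of signs in a tube is $(-,+,-)$ or a consecutive part of it. Choose $h_\pm$ accordingly among the arcs and the sides of the tube.

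**(c)** If necessary, add $\pm ix$ to the roots, with multiplicity $0$. Enlarge $C_0$ so that $|r_j|\le C_0x/2$. Put $\delta_j=|y-r_j|$. Let $\delta_*$ be the smallest and $d$ the second smallest of the $\delta_j$. Set
$$d_j=\max(d,\delta_j),\qquad p=\frac{\log d}{\log\rho},\qquad p_j=\frac{\log d_j}{\log\rho},\qquad \mathsf L=|\log\rho|.$$

Let $\mathcal D$ consist of $d$ and the $d_j$, each $d_j$ repeated $n_j$ times. These functions equal $|y|$ on $x=0$, so they match their counterparts on $x<0$. They are Lipschitz and satisfy $\rho^C\lesssim\mathsf d\lesssim\rho$. They dominate the distance to the finitely many Lipschitz graphs $y=\operatorname{Re}r_j$, which gives the measure bound in either coordinate system. Note that $1-C/\mathsf L\le p\le C$ and $|\nabla p|\lesssim1/(d\mathsf L)$.

On the cone $|y|\le3C_0x$, let $\chi_j$ be the partition of unity proportional to $(2-\delta_j/\delta_*)_+$, extended by continuity. Define
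$$\beta_j=xr_j'+p\,(y-r_j),\qquad \beta^0=\sum\chi_j\beta_j .$$
By conjugation symmetry, $\beta^0$ is real. Call $i$ *active* if $\delta_i\le2\delta_*$. We claim that, for active $i$ and every $j$,
$$|\beta_i-xr_j'-p_j(y-r_j)|\lesssim\delta_j/\mathsf L. \tag{3.2}$$

For $i=j$ this holds because $d_j\sim d$. For $i\ne j$ we have $d\le2\delta_j$ and $d_j\sim\delta_j$, and $\Delta:=r_i-r_j$ satisfies $|\Delta|\le3\delta_j$. Since $\Delta$ is a nonzero Puiseux series,
$$x\Delta'=\Delta\Bigl(\frac{\log|\Delta|}{\log\rho}+O(1/\mathsf L)\Bigr).$$
The left side of (3.2) is therefore
$$|x\Delta'-p_j\Delta+(p-p_j)(y-r_i)|\lesssim\frac1{\mathsf L}\Bigl(|\Delta|+|\Delta|\Bigl|\log\frac{|\Delta|}{d_j}\Bigr|+d\log\frac{d_j}d\Bigr)\lesssim\frac{d_j}{\mathsf L}.$$
This proves the claim.

In particular $|\beta_i-\beta_j|\lesssim d/\mathsf L$ for active $i,j$. The $\chi_j$ are locally constant where $\delta_*<d/2$, and $|\nabla\chi_j|\lesssim1/d$ elsewhere. Hence
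$$\beta^0_y=p+O(1/\mathsf L),\qquad \beta^0_x=O(1),\qquad \beta^0=O(\rho).$$
Let $X=x\partial_x+\beta^0\partial_y$. By (3.2) and the factorisation of $K_0$,
$$XK=\Bigl(\sum n_jp_j+O(1/\mathsf L)\Bigr)K+O(\rho^{M_2}).$$
Where $|y|\ge\frac34C_0x$, we have $p,p_j=1+O(1/\mathsf L)$ and $\beta^0=y+O(\rho/\mathsf L)$.

Now pass to the coordinates $(t,y)$, and put $\epsilon=\varepsilon_0+1/\mathsf L$. On the cone, $\alpha=t/Xt$ satisfies $\alpha=1+O(\epsilon)$ and $\nabla\alpha=O(\epsilon/\rho)$. Moreover $\alpha X=t\partial_t+\alpha\beta^0\partial_y$. So $\alpha\beta^0$ has all the required properties on the cone.

Finally, rename $t$ as $x$. Join $\alpha\beta^0$ to the function $y$ across $C_0|x|\le|y|\le2C_0|x|$, using a cutoff homogeneous of degree $0$. For $|y|\ge C_0|x|$, the resulting $\beta$ satisfies $\beta=y+O(\epsilon\rho)$ and $\beta_y=1+O(\epsilon)$. There $|k|\sim\rho^N$ and $xk_x+yk_y=Nk+O(\rho^{N+1})$. So (c) holds there with $\gamma=0$ and $q=N+1+O(\epsilon)$. ∎

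## 4. Two scales

Let $\tau$ be a large frequency. Put $\sigma=2/(N+2)$, $\nu=2\,(N+2)!$, $V=\tau^2k$ and $V_j=\partial_y^jV$. Define
$$m=\Bigl(\sum_{j=0}^NV_j^{\nu/(j+2)}\Bigr)^{1/\nu},\qquad \frac1\ell=\max_{1\le j\le N}\Bigl(\frac{|V_j|}{m^2}\Bigr)^{1/j},$$
$$\kappa=\frac1{m\ell},\qquad \eta=1-\Bigl(\frac V{m^2}\Bigr)^{\nu/2},\qquad\mu=m+\tau|k_y|.$$
Roughly, $m$ is the frequency in $y$, and $\ell$ is the length on which $V$ varies. From $|V_j|\le m^{j+2}$, $|V_j|\lesssim\tau^2\sim|V_N|$ and (3.1), we obtain
$$\tau^\sigma\lesssim m\lesssim\tau|k|^{1/2}+\tau^{2/3},\qquad \kappa\le1,\qquad \ell^N\lesssim(m/\tau)^2\lesssim\ell, \tag{4.1}$$
$$\tau|k_x|\lesssim\mu\lesssim m\ell^{-1/2}. \tag{4.2}$$
In particular, $m/\tau$ and $\ell$ are as small as we like if the square is small and $\tau$ is large. Separating the cases $\ell\le\delta^4$ and $\ell>\delta^4$ gives, for every $\delta>0$,
$$\tau\ell^{-1/2}\le\delta\tau\ell^{-3/4}+C_\delta m. \tag{4.3}$$
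For a short interval $I$ and any $y\in I$, Taylor's formula and $|V_N|\sim\tau^2$ give
$$H(x,I):=\sup_I|V(x,\cdot)|\sim\sum_{j\le N}|V_j(x,y)|\,|I|^j. \tag{4.4}$$

Write $f\in\mathcal S(w)$ if
$$|\partial_y^if|\lesssim w\ell^{-i}\quad(i\le2),\qquad |\partial_x\partial_y^if|\lesssim w\ell^{-i}\frac{\tau}{m\ell^{1/2}}\quad(i\le1).$$

**Lemma 5.** *We have $V_j\in\mathcal S(m^2\ell^{-j})$ for $j\le N$, $m^{\pm1}\in\mathcal S(m^{\pm1})$, $\eta\in\mathcal S(\kappa^2)$ and $\eta\ge\kappa^\nu$. The functions $m,\ell,\mu$ change by bounded factors when $\tau$ changes by a bounded factor and $x$ changes by at most $\tau^{-1+\sigma/2}$.*

*Proof.* The bounds on $y$-derivatives of $V_j$ follow from the definition of $\ell$ and from $\tau^2\lesssim m^2\ell^{-N}$.

On the vertical interval of radius $\ell$ about a point, Taylor's formula gives $|V|\lesssim m^2$ and $|V_1|\lesssim m^2/\ell$. So (3.1) and (4.1) give $|V_x|\lesssim\tau m\ell^{-1/2}$ there. Also $\ell^{N+1}|\partial_y^{N+1}V_x|\lesssim\tau m$. Interpolation on this interval gives the bounds on mixed derivatives.

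The assertions about $m^{\pm1}$ and $\eta=m^{-\nu}\sum_{j\ge1}V_j^{\nu/(j+2)}$ follow by the product and chain rules. The index $j$ attaining the maximum in the definition of $\ell$ has $|V_j|=m^{j+2}\kappa^j$, so $\eta\ge\kappa^\nu$. Using the same index,
$$|\partial_x\log m|+|\partial_x\log\ell|\lesssim\tau m^{-1/2}\lesssim\tau^{1-\sigma/2}.$$
Finally, $\tau k_y$ changes by $O(\tau^{\sigma/2})=O(m)$ over the stated distance. ∎

In particular $1/m$ is Lipschitz in $y$. So vertical lines can be cut into *cells*: intervals of length $\sim1/m$ on which $m$ varies by at most a factor $2$. By (4.4) and $|V_1|\le m^3$, we have $|V|\gtrsim m^2$ on a fixed fraction of each cell $I$. Poincaré's inequality gives
$$m\sup_I|u|^2+\int_Im^2|u|^2dy\lesssim\int_I\bigl(|u_y|^2+V^2m^{-2}|u|^2\bigr)dy. \tag{4.5}$$

Put $\omega=\ell^{-3/4}+m^{-1}\ell^{-2}$.

**Lemma 6.** *Fix $C_1$. If the square is small and $\tau$ is large, then $\int\omega\,dy\le C$ along every Lipschitz curve $x=x(y)$ in the square with $|x'|\le C_1m/\tau$.*

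*Proof.* We may assume the curve is compact. Let $\epsilon$ bound $m/\tau$, $\ell$ and the side of the square. We will choose $A$ large and then $\epsilon$ small. Write $m(y)$ and $\ell(y)$ for the values on the curve.

*Freezing $x$.* For a short interval $I$ put $\tilde H(y)=H(x(y),I)+|I|^{-2}$. By (4.4), $m(y)^2\lesssim\tilde H(y)$ for $y\in I$. By (3.1), for $y,y''\in I$,
$$\Bigl|\frac d{dy}V(x(y),y'')\Bigr|\lesssim\frac{m(y)}\tau\Bigl(\frac{\tilde H}{|I|}+\tau\tilde H^{1/2}\Bigr)\lesssim\Bigl(\frac\epsilon{|I|}+1\Bigr)\tilde H .$$
Gronwall's inequality gives, for any two parameters $y,y'\in I$ of the curve,
$$\tilde H(y)\sim\tilde H(y'),\qquad \sup_I|V(x(y),\cdot)-V(x(y'),\cdot)|\lesssim(\epsilon+|I|)\tilde H(y). \tag{4.6}$$

*Selecting points.* Choose $y_1$ minimising $\ell$, and remove all $y$ with $|y-y_1|<A\ell(y)$. Choose $y_2$ minimising $\ell$ on what remains, and continue in the same way. Then $|y_i-y_j|\ge A\max(\ell(y_i),\ell(y_j))$ for $i\ne j$. We claim that the number of selected points is bounded.

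Let $I$ be the interval between two selected points $y_*$ and $y_i$. Since $|I|\ge A\ell(y_i)$, (4.4) gives
$$H(x(y_i),I)\gtrsim A\,m(y_i)^2\gtrsim A\bigl(|V(x(y_i),y_i)|+|I|^{-2}\bigr).$$
By (4.6), it follows that
$$|V(x(y_*),y_i)|\lesssim(A^{-1}+\epsilon)H(x(y_*),I).$$
Consider the Taylor terms $|V_j(x(y_*),y_*)|\,|I|^j/j!$ for $0\le j\le N$. For large $A$ and small $\epsilon$, the last inequality and (4.4) show that the largest term cannot exceed $2N$ times each of the others. So two nonzero terms of different degrees are comparable. For fixed $y_*$, this confines $|I|$ to at most $C_N$ dyadic intervals $[2^i,2^{i+1})$.

On the other hand, any set of more than $8^{C_N+1}$ reals has nested subsets, each with at least two points, of diameters $\Delta_0,\dots,\Delta_{C_N+1}$ with $\Delta_{i+1}\le\Delta_i/8$. A point of the last subset has another point at distance in $[\Delta_i/2,\Delta_i]$ for each $i$. These distances lie in different dyadic intervals. This proves the claim.

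*Summation.* Every $y$ is removed at some step $i$. Then $\ell(y)\ge\ell(y_i)$ and $|y-y_i|<A\ell(y)$. Apply (4.4) and (4.6) on an interval of length $A\ell(y)$ containing both points. This gives $m(y)\gtrsim m(y_i)\ge1/\ell(y_i)$. Hence
$$\omega(y)\lesssim|y-y_i|^{-3/4}+\frac{\ell(y_i)}{(\ell(y_i)+|y-y_i|)^2}.$$
Integrate, and sum over the boundedly many $i$. ∎

## 5. Dyadic estimates

### Conventions

Fix $r_1$, independent of $n$, so small that the preceding results hold on $Q_{4r_1}$. Let $v\in C_c^\infty(Q_r)$ with $r\le r_1$, and let $s\in\{1,3,6\}$. Put
$$\Lambda(\xi)=\langle\xi\rangle^s\langle\xi/\theta\rangle^n,\qquad \mathcal R=\|Lv\|_{1-s}^2+\|v\|_{-s-3}^2 .$$
The constant in $O(\mathcal R)$ may depend on $n$ and on all auxiliary parameters, but never on $v$, $\theta$ or $L$.

Let $\phi$ be a product of coefficients of $L$ or their first derivatives, possibly times a fixed smooth function. Its Fourier transform in $x$ satisfies
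$$\sup_y\int|\hat\phi(\zeta,y)|\,\langle\zeta\rangle^{60}\langle\zeta/\theta\rangle^{2n}d\zeta\le C_n. \tag{5.1}$$
We use this with Schur's test and the inequality $\Lambda(\xi')\le C_n\Lambda(\xi)\Lambda(\xi-\xi')$. In particular, multiplication by $\phi$ is bounded in all the norms $\|\cdot\|_j$ that occur. Since $\|v_y\|_{j-1}^2\le\|v\|_j\|v_{yy}\|_{j-2}$, we get
$$\|v_y\|_{j-1}\le C_n(\|v\|_j+\|Lv\|_{j-2}). \tag{5.2}$$

Take a smooth real $\varphi$, supported in $\frac12\le|\xi|\le2$, with $\sum_{\tau\in2^{\mathbb Z}}\varphi(\xi/\tau)^2=1$ for $\xi\ne0$. Define the symbol $\psi(\xi)=(4^{-|j|}\xi^j\varphi(\xi))_{j\in\mathbb Z}$, with values in the square-summable sequences, and set
$$u=u_\tau=T_\tau v,\qquad T_\tau=\psi(D/\tau)\Lambda(D)^{-1}.$$
The reason for using vector values is that $\frac14\tau|u|\le|u_x|\le4\tau|u|$ holds *pointwise*. Write $u^0$ for the component $j=0$, and a dot for the real inner product. Put
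$$E=m|u|^2+m^{-1}|u_y|^2,\qquad G=|Pu|\,(|u|+m^{-1}|u_y|),\qquad \mathcal E[w]=\sum\int wE .$$
Then
$$|u_y|^2+|k||u_x|^2\lesssim mE,\qquad |u||u_y|\le E,\qquad |k||u||u_x|\lesssim mE/\tau. \tag{5.3}$$

Sums run over dyadic $\tau\ge\tau_0$, and integrals are over $Q_{2r}$. All sums converge because $v$ is smooth. By (5.2), increasing $\tau_0$ changes them by $O(\mathcal R)$, and $\mathcal E[\tau^{-8}]=O(\mathcal R)$. We choose $\tau_0$ last, and $o(1)$ refers to $\tau_0\to\infty$. For instance, $\ell^{-1/2}=o(1)\,m$.

The kernel of $T_\tau$ is $\Lambda(\tau)^{-1}\tau\mathcal K(\tau x)$, where the Schwartz seminorms of $\mathcal K$ are bounded independently of $\tau$ and $\theta$. So on $|x|\ge3r/2$, the $L^2$ norms of $u$ and $\nabla u$ are $O(\tau^{-20}\mathcal R^{1/2})$. When integrating by parts we tacitly insert a fixed cutoff in $x$, at a total cost $O(\mathcal R)$. With this convention, for Lipschitz $\phi$,
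$$-\int\phi\,u\cdot Pu=\int\phi(|u_y|^2+k|u_x|^2)+\phi_y\,u\cdot u_y+\phi_xk\,u\cdot u_x, \tag{5.4}$$
$$-2\int\phi\,u_y\cdot Pu=\int\phi_y|u_y|^2-(\phi k)_y|u_x|^2+2\phi_xk\,u_x\cdot u_y. \tag{5.5}$$

Call a family of weights $0\le w_\tau\le\tau^2$ *slow* if, for large $\tau$,
$$w_\tau(x,y)\le Cw_{\tau'}(x',y)+\tau^{-20}\quad\text{whenever }\ \tau/4\le\tau'\le4\tau,\ \ |x-x'|\le\tau^{-1+\sigma/2}.$$
The weights $1$ and $|x|^B$ are slow. By Lemma 5, the factors $\tau,m,\ell$ that we attach to weights below preserve slowness.

### Three estimates

**Lemma 7.** *For slow $w$,*
$$\sum\int w|Pu|^2\le C_n\sum\int w\mu^2|u|^2+O(\mathcal R). \tag{5.6}$$
*Consequently,*
$$\sum\int wG\le C_n\mathcal E[w\ell^{-1/2}]+O(\mathcal R). \tag{5.7}$$

*Proof.* We have
$$Pu=T_\tau Lv+[k,T_\tau]v_{xx}+k_xu_x-T_\tau\bigl((k_x+bk)v_x+cv\bigr).$$
The first term contributes $O(\mathcal R)$, and the third is $O(\mu|u|)$ by (4.2). In the other two terms write $v=v'+v''$, where
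$$v'=\sum_{\tau/4\le\tau'\le4\tau}\Lambda(D)\varphi(D/\tau')u^0_{\tau'} .$$
The frequencies of $v''$ satisfy $|\xi|\le\tau/4$ or $|\xi|\ge4\tau$. By (5.1), its contribution has $L^2$ norm at most $C_n\tau^{-10}\|v\|_{-s-3}$.

For $v'$, Taylor's formula and (4.2) give
$$\tau^2|k(x,y)-k(x',y)|+\tau(|k_x|+|k|)(x',y)+1\lesssim\mu(x,y)\langle\tau(x-x')\rangle^2 .$$
So the contribution of $v'$ is bounded pointwise by
$$C_{n,A}\,\mu(x,y)\sum_{\tau'}\int\tau\langle\tau(x-x')\rangle^{-A}|u_{\tau'}(x',y)|\,dx'$$
for every $A$. For large $A$, the part $|x-x'|>\tau^{-1+\sigma/2}$ contributes $O(\mathcal R)$. On the rest, use Cauchy–Schwarz, slowness and Lemma 5. This proves (5.6).

For (5.7), use $G\lesssim\ell^{-1/2}E+\ell^{1/2}m^{-1}|Pu|^2$, then (5.6) and (4.2). ∎

**Lemma 8.** *If $w$ is slow and $|\nabla w|\le\tau^{\sigma/2}w$, then*
$$\mathcal E[wm]\le C\sum\int w|u_y|^2+O(\mathcal R),$$
*with $C$ independent of $n$.*

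*Proof.* Take $\phi=wV/m^2$ in (5.4). By Lemma 5, $|\phi|\le w$, $|\phi_y|\lesssim wm$ and $|\phi_x|=o(1)w\tau$. Also $\phi k|u_x|^2\sim wV^2m^{-2}|u|^2$. Hence
$$\int wV^2m^{-2}|u|^2\lesssim\int w\bigl(|u_y|^2+m|u||u_y|+o(1)mE+G\bigr).$$
The weight $w$ varies by at most a factor $2$ on each cell. Combine the last inequality with (4.5) and (5.7), and absorb. ∎

The next lemma is the only place where the sign pattern in Lemma 4(b), and hence (H3), is used.

**Lemma 9.** *Let $W=W(x)\ge0$ be Lipschitz, with $\tau W|x|^B$ slow. Then*
$$\mathcal E[\tau W|x|^B\ell^{-3/4}]\le C_n\mathcal E[(W+|W'|)m]+O(\mathcal R).$$

*Proof.* Let $\chi$ be a cutoff function of $|k|/(c_0\rho^{M_1})$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Put $w=W|x|^B\chi^2$, which vanishes outside the tubes. Split a tube along $h_\pm$ into its lower, middle and upper parts $T_-,T_0,T_+$. Set
$$\mathcal F=\int\Bigl(|w_y|+|(\sqrt w)_y|^2+\frac m\tau|w_x|\Bigr)E+wG .$$

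*The parts where $k\le0$.* With $a=1/m$, define
$$e=a(|u_y|^2-k|u_x|^2)-a_y\,u\cdot u_y+C_2m\eta|u|^2,\qquad J=2ak\,u_x\cdot u_y-a_yk\,u\cdot u_x .$$
We have $|a_y|\lesssim\kappa$. Where $\kappa$ is small, $|V|\ge m^2/2$. Elsewhere $\eta\gtrsim1$. So, for a large fixed $C_2$,
$$e\sim E,\qquad|J|\le C_1(m/\tau)\,e\qquad\text{on }\{k\le0\}.$$

Direct differentiation gives
$$\begin{aligned}e_y+J_x={}&Pu\cdot(2au_y-a_yu)-m(a^2k)_y|u_x|^2-a_{yy}\,u\cdot u_y\\&+2a_xk\,u_x\cdot u_y-a_{xy}k\,u\cdot u_x+C_2(m\eta|u|^2)_y .\end{aligned}$$
Here $|(V/m^2)_y|\lesssim\kappa/\ell$. For small $\kappa$ this follows from $|V|/m^2=(1-\eta)^{2/\nu}$, and otherwise from $V/m^2\in\mathcal S(1)$. By Lemma 5, the second, third and sixth terms are $O(m^{-1}\ell^{-2}E)$, and the fourth and fifth are $O(\ell^{-1/2}E)$. Therefore
$$|e_y+J_x|\lesssim\omega E+G .$$

For $\delta>0$, let $\zeta$ be $J/(|e|+\delta)$ truncated to $[-C_1m/\tau,C_1m/\tau]$. Let $\Theta$ be the Lipschitz solution of $\Theta_y+\zeta\Theta_x=\omega$ with $\Theta(x,0)=0$. By Lemma 6, $|\Theta|\le C$, independently of $u$, $\tau$ and $\delta$. On $T_-$ we have $J\Theta_x+(e+\delta)\Theta_y=\omega(e+\delta)$.

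Apply the divergence theorem on $T_-$ to $w\exp(-C_3\Theta)\,(J,e+\delta)$, with $C_3$ large, and let $\delta\to0$. There is no flux through $g_-$, since $w=0$ there. The flux through $h_-$ is comparable to $\int_{h_-}wE\,dx$, because $|h_-'J|\le e/2$. Reversing the direction of $y$ treats $T_+$. We obtain
$$\int_{T_\pm}w\omega E+\int_{h_\pm}wE\,dx\lesssim\mathcal F. \tag{5.8}$$

*The part where $k\ge0$.* Integrate $w\,u\cdot Pu$ by parts over $T_0$, and bound the boundary terms by (5.8). This gives
$$\int_{T_0}w(|u_y|^2+V|u|^2)\lesssim\mathcal F.$$
Cut each vertical segment of $T_0$ into cells and one shorter interval adjacent to $h_-$. Apply (4.5) to $\sqrt w\,u$ on the cells. On the remaining interval use the boundary value at $h_-$, which is controlled by (5.8). It follows that $\int_{T_0}wmE\lesssim\mathcal F$. Since $\ell^{-3/4}\le m$, the three parts together give
$$\int w\ell^{-3/4}E\lesssim\mathcal F.$$

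*Conclusion.* Where $\chi\ne1$, we have $m\gtrsim\tau\rho^{M_1/2}$ and $\ell\gtrsim\rho^{M_1}$. Also $|\nabla\chi|\lesssim\rho^{-M_1}$. Since $B\ge3M_1$, multiplying by $\tau$ and summing yields
$$\mathcal E[\tau W|x|^B\ell^{-3/4}]\lesssim\mathcal E[(W+|W'|)m]+\sum\int\tau W|x|^BG+O(\mathcal R).$$
Apply (5.7) and then (4.3) to the last sum, and absorb. ∎

## 6. The estimate near the origin

The first lemma uses only the form (2.1) of $L$ and the decay of $\Lambda^{-1}$.

**Lemma 10.** $\displaystyle-\sum\int xk_x|u^0_x|^2\le o(1)\,\mathcal E[m]+O(\mathcal R)$.

*Proof.* Write $\equiv$ for equality up to an error bounded by
$$C_n\bigl(\|v\|_{-s}^2+\|v\|_{-s}\|v_y\|_{-s}\bigr)+O(\mathcal R).$$
Since $m\gtrsim\tau^\sigma$, such errors are allowed in the statement. Define
$$\mathcal Q(\phi,p)=\frac1{4\pi^2}\iiint\hat\phi(\xi-\xi',y)\,p\Bigl(\frac{\xi+\xi'}2\Bigr)\hat v(\xi',y)\overline{\hat v(\xi,y)}\,d\xi'd\xi\,dy .$$
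For real $\phi$ as in (5.1), and the real symbols $p_1,p_2$ used below,
$$\begin{aligned}\operatorname{Re}(\phi\,p_1(D)v,\,p_2(D)v)&\equiv\mathcal Q(\phi,p_1p_2),\\ \operatorname{Re}(\phi\,p_1(D)v,\,ip_2(D)v)&\equiv\tfrac12\mathcal Q(\phi_x,p_1'p_2-p_1p_2').\end{aligned}\tag{6.1}$$
The first formula requires total order at most $\langle\xi\rangle^2\Lambda^{-2}$, and the second at most $\langle\xi\rangle^3\Lambda^{-2}$.

To prove (6.1), expand the symmetric and antisymmetric parts of $p_1(\xi')p_2(\xi)$ about the midpoint. By parity, the remainders involve two and three derivatives respectively. With $\zeta=\xi-\xi'$, they are bounded by $C_n\langle\zeta\rangle^{20}\Lambda(\zeta)^2/(\Lambda(\xi)\Lambda(\xi'))$. So (5.1) applies.

Choose a smooth even $p_0>0$, comparable to $1$ on $[-1,1]$, such that $a(\xi)=\xi p_0(\xi)$ equals $2\int_\xi^\infty\Lambda^{-2}$ for $\xi\ge1$. Then $p_0$ is an elliptic symbol of order $\Lambda^{-2}$, uniformly in $\theta$, and $a'=-2\Lambda^{-2}$ for $|\xi|\ge1$. Put $h=1-xb$. Cutting off $b$ away from the support of $v$, we may assume $h\ge0$.

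The operator $A=ixa(D)+\frac12a'(D)$ is skew-adjoint and commutes with $\partial_y$. By (6.1),
$$\begin{aligned}0\equiv\operatorname{Re}(Lv,Av)&\equiv-\tfrac12\mathcal Q\bigl((xk)_x,2\xi a-\xi^2a'\bigr)+\mathcal Q(xk_x+xbk,\xi a)-\tfrac12\mathcal Q(k,\xi^2a')\\&\equiv-\mathcal Q(xk_x,\xi^2\Lambda^{-2})-\mathcal Q(hk,\xi a).\end{aligned}$$
Similarly, using (6.1) also for $v_y$, together with (5.2),
$$0\equiv\operatorname{Re}(Lv,hp_0(D)v)\equiv-\int_{\mathbb R^2} h\,|\sqrt{p_0}(D)v_y|^2-\mathcal Q(hk,\xi a).$$
So $\mathcal Q(xk_x,\xi^2\Lambda^{-2})$ is nonnegative up to an allowed error. Finally, apply (6.1) with the vector symbol $p_1=p_2=(\xi\varphi(\xi/\tau)/\Lambda)_\tau$. This gives $\mathcal Q(xk_x,\xi^2\Lambda^{-2})\equiv\sum\int xk_x|u^0_x|^2$. ∎

**Lemma 11.** *Let $\varepsilon_0$ be small, independently of $n$. For each $n$ there is $r(n)>0$ such that, for $s\in\{1,3,6\}$ and all $\theta\geq1$,*
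$$\|v\|_{-s}\le C_n\|Lv\|_{1-s},\qquad v\in C_c^\infty(Q_{r(n)}).$$

*Proof.* First take $\phi=-k_y$ in (5.5). This gives
$$\int\tau^2k_y^2|u|^2\lesssim\int mE+|Pu||u_y|.$$
With (5.6) and Cauchy–Schwarz, we obtain
$$\sum\int|Pu|^2\le C_n\mathcal E[m]+O(\mathcal R). \tag{6.2}$$

By Lemma 8 and Plancherel's theorem, $\mathcal E[m]\le C\sum\int|u^0_y|^2+O(\mathcal R)$. Apply (5.5) to $u^0$ with $\phi=\beta$. By Lemma 4(c),
$$\tfrac12\int|u^0_y|^2\le\int(qk+\gamma-xk_x)|u^0_x|^2-2\beta\,u^0_y\cdot Pu^0-2\beta_xk\,u^0_x\cdot u^0_y .$$
Use Lemma 10, (6.2) and $|\beta|+|k|\lesssim r$. Then
$$\mathcal E[m]\le C\sum\int(qk+\gamma)|u^0_x|^2+(C_nr^{1/2}+o(1))\mathcal E[m]+O(\mathcal R). \tag{6.3}$$

*The term $\gamma$.* By its definition, $|\gamma|\lesssim|\nabla k|+|k|$. Together with $|\gamma|\lesssim|x|^{M_2}$, (4.1) and (4.2), this gives
$$\tau^2|\gamma|\lesssim\tau m\min\bigl(\ell^{-1/2},|x|^{M_2}\ell^{-N/2}\bigr)\lesssim\tau m\,|x|^{B+1}\ell^{-3/4}.$$
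In the last step we used the first entry if $\ell\le|x|^{4(B+1)}$, and the second otherwise. Lemma 9 with $W=1$ now yields
$$\sum\int|\gamma||u^0_x|^2\le C_nr\,\mathcal E[m]+O(\mathcal R).$$

*The term $qk$.* The error term in the formula for $q$ contributes at most $C(\varepsilon_0+\delta)\mathcal E[m]$, where $\delta=1/|\log r|$. For $\mathsf d\in\mathcal D$, put
$$p=\frac{\log\mathsf d}{\log\rho},\qquad p_\tau=\frac{\log(\mathsf d+1/m)}{\log(\rho+1/m)} .$$
For large $\tau$, Lemma 5 gives $0\le p_\tau\le C$, $|\partial_yp_\tau|\lesssim\delta m$ and $|\partial_xp_\tau|\lesssim\delta\tau$. Take $\phi=p_\tau$ in (5.4) for $u^0$, and drop the term $p_\tau|u^0_y|^2\ge0$. By (5.3) and (5.7),
$$\sum\int p_\tau k|u^0_x|^2\le(C\delta+o(1))\mathcal E[m]+O(\mathcal R).$$

Where $\mathsf d\ge\delta/m$, we also have $\rho\gtrsim\delta/m$, so $|p-p_\tau|\lesssim\delta\log(1/\delta)$. The set $\{\mathsf d<\delta/m\}$ occupies a fraction $O(\delta)$ of each cell, and $p-p_\tau$ is bounded on it. By the supremum bound in (4.5),
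$$\sum\int|p-p_\tau||k||u^0_x|^2\lesssim\delta\log(1/\delta)\,\mathcal E[m].$$

Substituting these estimates in (6.3) gives
$$\mathcal E[m]\le\bigl(C\varepsilon_0+C\delta\log(1/\delta)+C_nr^{1/2}+o(1)\bigr)\mathcal E[m]+O(\mathcal R).$$
Fix $\varepsilon_0$ with $C\varepsilon_0<\frac14$; this choice does not involve $n$. Then choose $r$ small in terms of $n$, and $\tau_0$ large. We get $\|v_y\|_{-s}^2\le C_n\mathcal R$ for $v\in C_c^\infty(Q_r)$.

If $v$ is supported in a smaller square $Q_{r(n)}$, then $\|v\|_{-s}\le2r(n)\|v_y\|_{-s}$. For small $r(n)$, this absorbs the term $\|v\|_{-s-3}$ in $\mathcal R$. ∎

## 7. Away from the origin, and the proof of Proposition 3

**Lemma 12.** *Let $r_1$ be small, independently of $n$. Let $\chi$ be a smooth function vanishing near $0$. Then, for $v\in C_c^\infty(Q_{r_1})$,*
$$\|\chi v\|_{-1}+\|\chi v_y\|_{-1}\le C_{n,\chi}\bigl(\|Lv\|_0+\|v\|_{-4}\bigr).$$

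*Proof.* Take $s=1$ and $r=r_1$. For small $\epsilon>0$, the support of $\chi$ is covered by the sets $\{f>0\}$, where $f$ is one of
$$\pm x-\epsilon,\qquad\pm y-C_0\sqrt{x^2+\epsilon^2}.$$
By symmetry we treat the plus signs. Put $W=f_+^\lambda$ and $\dot W=\lambda f_+^{\lambda-1}$, with $\lambda\ge200/\sigma$. Then $W\le\dot W/\lambda$.

Where $f<\tau^{-\sigma/4}$, the functions $W,\dot W,\nabla\dot W$ are $O(\tau^{-49})$. Elsewhere, the logarithmic derivatives of $W$ and $\dot W$ are $O(\lambda\tau^{\sigma/4})$. So for large $\tau$ the weights below are slow, with a constant independent of $\lambda$. Lemma 8, applied to $\dot W+\tau^{-20}$, gives
$$\mathcal E[\dot Wm]\le C\sum\int\dot W|u_y|^2+O(\mathcal R). \tag{7.1}$$
We show that $\mathcal E[\dot Wm]=O(\mathcal R)$ when $\lambda$ is large.

*Case $f=x-\epsilon$.* Here $W'=\dot W$. Integration by parts gives
$$\int Pu\cdot(2Wu_x-W'u)=\int2W'|u_y|^2+Wk_x|u_x|^2+W''k\,u\cdot u_x .$$
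By (7.1), (4.2), (5.3) and (5.7),
$$\mathcal E[\dot Wm]\le C_n\mathcal E[\tau W\ell^{-1/2}]+O(\mathcal R).$$
Since $x\ge\epsilon$ on the support of $W$, (4.3) and Lemma 9 bound the right side by
$$C_{n,\epsilon}(\delta+C_\delta/\lambda)\,\mathcal E[\dot Wm]+O(\mathcal R).$$
Choose $\delta$ small, then $\lambda$ large, and absorb.

*Case $f=y-C_0\sqrt{x^2+\epsilon^2}$.* Here $W_y=\dot W$ and $|W_x|\le C_0\dot W$. On the support of $W$, the quantities $|k|$, $m/\tau$ and $\ell$ are bounded below in terms of $\epsilon$. By (5.4) and (5.5),
$$-\int Pu\cdot(2Wu_y+\dot Wu)=\int2\dot W|u_y|^2-Wk_y|u_x|^2+2W_xk\,u_x\cdot u_y+\dot W_y\,u\cdot u_y+\dot W_xk\,u\cdot u_x .$$
By (7.1), (5.3) and (5.7),
$$\mathcal E[\dot Wm]\le\bigl(Cr_1^{1/2}+C_{n,\epsilon}/\lambda+o(1)\bigr)\mathcal E[\dot Wm]+O(\mathcal R).$$
The constant $C$ is independent of $n$ and $\epsilon$. So we can absorb for small $r_1$ and large $\lambda$.

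Thus $\sum\int(|u|^2+|u_y|^2)$, taken over a neighbourhood of the support of $\chi$, is $O(\mathcal R)$. To estimate $T_\tau(\chi v)$ and $T_\tau(\chi v_y)$, split $v=v'+v''$ as in Lemma 7. The part $v''$ is negligible by frequency separation. By the decay of the kernels, the part $v'$ involves, up to negligible errors, only the values of $u_{\tau'}$ and $\partial_yu_{\tau'}$ in that neighbourhood. Squaring and summing over $\tau$ proves the lemma. ∎

**Proof of Proposition 3.** Fix $r_0$ with $2r_0\le\min(r_1,r(0))$, and let $v\in C_c^\infty(Q_{r_0})$. Given $n$, take $\chi_0\in C_c^\infty(Q_{r(n)})$ equal to $1$ near $0$.

Apply Lemma 11 with $s=3$ to $\chi_0v$. The commutator $[L,\chi_0]$ has order one, and its coefficients vanish near $0$. So Lemma 12 controls both $\|[L,\chi_0]v\|_{-2}$ and $\|(1-\chi_0)v\|_{-3}$. Therefore
$$\|v\|_{-3}\le C_n(\|Lv\|_0+\|v\|_{-4}). \tag{7.2}$$

It remains to remove the last term without shrinking $r_0$. Choose $\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$, and put $v^\flat=\hat\phi(D/\theta)v$. For large $\theta$ we have $v^\flat\in C_c^\infty(Q_{2r_0})$. With $\zeta=\xi-\xi'$,
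$$|\hat\phi(\xi/\theta)-\hat\phi(\xi'/\theta)|\,\langle\xi'/\theta\rangle^n\le C_n\theta^{-1}|\zeta|\,\langle\zeta/\theta\rangle^n .$$
Hence (5.1) gives
$$\|\langle D\rangle^{-5}[L,\hat\phi(D/\theta)]v\|_{L^2}\le C_n\theta^{-1}\|v\|_{-3}.$$
Lemma 11, with $n=0$ and $s=6$, now yields
$$\|\langle D\rangle^{-6}v^\flat\|_{L^2}\le C\|\langle D\rangle^{-5}Lv^\flat\|_{L^2}\le C_n\bigl(\|Lv\|_0+\theta^{-1}\|v\|_{-3}\bigr). \tag{7.3}$$

Given $A\ge1$, for large $\theta$ we have $|\hat\phi(\xi/\theta)|\ge\frac12$ on $|\xi|\le A$. Thus
$$\|v\|_{-4}\le A^{-1}\|v\|_{-3}+C_A\|\langle D\rangle^{-6}v^\flat\|_{L^2}.$$
Insert this and (7.3) into (7.2). Choose $A$ large and then $\theta$ large, both in terms of $n$, and absorb. This proves Proposition 3, and with it Theorem 1. ∎
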